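\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lema}[teor]{Lemma}
\newtheorem{coro}[teor]{Corollary}
\theoremstyle{definition}
\newtheorem{nota}[teor]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\begin{document}
\title[Hyperinvariant subspaces for Bishop operators]
{Hyperinvariant subspaces for Bishop and weighted translation operators. The case of finite Lyapunov exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the Bishop operator $T_\alpha f(x)=x\,f(\{x+\alpha\})$ has a nontrivial hyperinvariant subspace in $L^p[0,1)$ for every $\alpha$ and every $1\le p\le\infty$. Earlier results required an arithmetic condition on $\alpha$. More generally, every weighted translation operator over an ergodic automorphism of a nonatomic standard probability space has a continuum of hyperinvariant subspaces, provided that the weight is bounded and its logarithm is integrable. After normalization, the iterates of the operator are governed by a scalar cocycle with null Lyapunov exponent, which may oscillate without bound. We correct it, by a coboundary with a nonnegative transfer function, into a cocycle whose generator and ergodic Hilbert transform are both uniformly small. This yields entire functions of small type dominated by the cocycle along almost every orbit and, from them, bounded vectors with arbitrarily small local spectrum.
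\end{abstract}
\maketitle

\section{Introduction}\label{sec-intro}\noindent
This paper deals with the invariant subspace problem for the Bishop operators
\[
T_\alpha f(x)=x\,f(\{x+\alpha\})\,,\qquad f\in L^p[0,1)\,,
\]
where $\{\cdot\}$ is the fractional part, and for the wider class of weighted translation operators $Tf=\varphi\,(f\circ\tau)$, where $\tau$ is an ergodic automorphism of a nonatomic probability space $(X,\mu)$ and $\varphi$ is a bounded complex weight. In the 1950s Bishop proposed $T_\alpha$, with $\alpha$ irrational, as a possible operator without nontrivial closed invariant subspaces. An account of the problem is given in Chalendar and Partington~\cite{chpa}.
\par
Davie~\cite{davi} proved that $T_\alpha$ has hyperinvariant subspaces if $\alpha$ is not a Liouville number. MacDonald~\cite{macd} extended this to analytic weights, and Flattot~\cite{flat} included some Liouville numbers. The best result that we know of is due to Chamizo et al.~\cite{cgmu}, and requires that the denominators $q_j$ of the convergents of $\alpha$ satisfy
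\[
\log q_{j+1}=O\big(q_j/(\log q_j)^3\big)\,.
\]
This condition fails on a residual set of $\alpha$. These works rest on the criteria of Wermer~\cite{werm} and Atzmon~\cite{atzm}, which ask for vectors whose normalized orbits grow so slowly that $\sum_{n\in\Z}\log^+\|T^nf\|/(1+n^2)<\infty$. It is also shown in~\cite{cgmu} that this method cannot be applied to $T_\alpha$ when $\alpha$ is too well approximated by rationals.
\par
Here we settle the problem for every $\alpha$. Our only assumption on the bounded weight is that $\log|\varphi|$ is integrable. Let $\rho=\exp\int_X\log|\varphi|\,d\mu$. We prove that for every $\lambda$ with $|\lambda|=\rho$ and every $\delta>0$ there is a nonzero function $f$ such that
\begin{equation}\label{goal}
\|(T-\lambda)^kf\|_\infty\le 3\,\delta^k\quad\text{for all } k\ge0\,.
\end{equation}
From this we obtain a strictly increasing chain of hyperinvariant subspaces, indexed by $\delta\in(0,2\rho)$, in each $L^p(\mu)$ with $1\le p\le\infty$. No regularity of $\varphi$ and no arithmetic or spectral property of $\tau$ is needed.
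\par
We share a point of view with Caraballo et al.~\cite{clos}, who study reaction-diffusion equations governed by a scalar cocycle with null Lyapunov exponent. If the cocycle is not a coboundary, it oscillates without bound. They describe the dynamics through the upper boundary map of the attractor, which records the largest solution compatible with a cut-off. This map is positive exactly at the points where the cocycle is bounded in the past, it becomes positive everywhere when a small positive exponent is added, and it follows the linear equation while the cut-off is inactive. We use a similar boundary map, two-sided and discrete, for the eigenvalue equation of $T$. The new point is to apply it infinitely many times, with added exponents tending to zero, so as to control a nonlocal quantity: the Hilbert transform of the cocycle along the orbits.
\par
The paper is arranged as follows. Section~\ref{sec-basic} fixes the notation and states the classical theorems that we use.
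\par
In Section~\ref{sec-cocycles} we show that every integrable real function with zero mean has the form $w+v\circ\tau-v$, where $v\ge0$ and both $w$ and its ergodic Hilbert transform are uniformly small. The scheme of successive corrections on sets of summable measure is of the kind used by Kochergin~\cite{koch} for cocycles and by Kislyakov~\cite{kisl} for Fourier series. The splitting in Lemma~\ref{lema-split} is an analogue of the decomposition of Hardy space functions due to Jones~\cite{jone}, and we obtain it by the usual duality argument from a weak type inequality.
\par
Section~\ref{sec-entire} constructs, along almost every orbit, an entire function of small exponential type which is dominated by the cocycle. The deterministic step is a variant of the easier part of the Beurling--Malliavin theorem~\cite{bema}, as presented by Mashreghi et al.~\cite{manh}; we use H\"ormander's estimates for it, as in Cohen~\cite{cohe}. The logarithmic integral of our majorant need not converge absolutely. Entire functions were used to find invariant subspaces of bilateral shifts by Domar~\cite{doma}, under regularity conditions on the weight.
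\par
Finally, in Section~\ref{sec-main} we add up these functions over the orbits to obtain~\eqref{goal}, and we deduce the main result, Theorem~\ref{teor-main}. We apply it to Bishop operators and give a parallel result for bilateral shifts with ergodic weights. Remark~\ref{nota-hs} explains the relation, when $p=2$, with the work of Haagerup and Schultz~\cite{hasc} on finite factors.

\section{Basic notions}\label{sec-basic}\noindent
Throughout the paper $(X,\mu)$ is a standard Borel space with a nonatomic probability measure, and $\tau:X\to X$ is a Borel automorphism which preserves $\mu$ and is ergodic. In particular $\tau$ is aperiodic, so that for each $N\ge1$ every set of positive measure contains a set $D$ of positive measure with $D\cap\tau^nD=\emptyset$ for $0<|n|\le N$. We write $L^p=L^p(\mu)$.
\par
A {\em weight\/} is a bounded Borel function $\varphi:X\to\C$ with $\log|\varphi|\in L^1$. Its {\em Lyapunov exponent\/} is $\log\rho=\int_X\log|\varphi|\,d\mu$, and the associated {\em weighted translation operator\/} is
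\[
Tf=\varphi\,(f\circ\tau)\,.
\]
For the bilinear pairing $\langle f,g\rangle=\int_X fg\,d\mu$ we have $\langle Tf,g\rangle=\langle f,T'g\rangle$, where
\begin{equation}\label{transpose}
T'g=(\varphi\circ\tau^{-1})\,(g\circ\tau^{-1})\,.
\end{equation}
Thus $T'$ is a weighted translation operator over $\tau^{-1}$ with the same $\rho$.
\par
For a real function $r$ on $X$, the additive cocycle $S_nr$, $n\in\Z$, is defined by $S_0r=0$ and $S_{n+1}r=S_nr+r\circ\tau^n$. It satisfies $S_{n+1}r=r+(S_nr)\circ\tau$. In the same way, the normalized multiplicative cocycle of $\varphi$ is defined for almost every $x$ by
\begin{equation}\label{cocycle}
c(0,x)=1\,,\qquad c(n+1,x)=\rho^{-1}\varphi(\tau^nx)\,c(n,x)\,,\quad n\in\Z\,.
\end{equation}
Then $|c(n,x)|=\exp S_nr(x)$ for $r=\log|\varphi|-\log\rho$. This function has zero mean, so that $c$ has null Lyapunov exponent.
\par
Let $T$ be a bounded operator on a complex Banach space $Y$, and $T^*$ its Banach space adjoint. A closed subspace of $Y$ is {\em hyperinvariant\/} if it is invariant under every bounded operator commuting with $T$, and it is {\em nontrivial\/} if it differs from $\{0\}$ and $Y$. For $\lambda\in\C$ and $\delta>0$ we consider the linear subspace
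\[
\cE_T(\lambda,\delta)=\Big\{f\in Y\;\Big|\;\sup_{k\ge0}\,\delta^{-k}\|(T-\lambda)^kf\|<\infty\Big\}
\]
and its closure $\cN_T(\lambda,\delta)$. Both are nondecreasing in $\delta$. The following facts are standard in local spectral theory.
\begin{lema}\label{lema-local}
For $\lambda,\lambda'\in\C$ and $\delta,\delta'>0$:
\begin{itemize}
\item[(i)] $\cN_T(\lambda,\delta)$ is hyperinvariant;
\item[(ii)] $\cE_T(\lambda',\delta)\subseteq\cE_T(\lambda,\delta+|\lambda-\lambda'|)$;
\item[(iii)] if $|\lambda-\lambda'|>\delta+\delta'$, every $g\in\cE_{T^*}(\lambda',\delta')$ vanishes on $\cN_T(\lambda,\delta)$.
\end{itemize}
\end{lema}
\begin{proof}
An operator commuting with $T$ maps $\cE_T(\lambda,\delta)$ into itself, which gives (i). For (ii), expand $((T-\lambda')+(\lambda'-\lambda))^k$ by the binomial formula. For (iii), take $f\in\cE_T(\lambda,\delta)$ and expand the $k$-th power of $\lambda'-\lambda=(T-\lambda)-(T-\lambda')$:
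\[
|\lambda'-\lambda|^k\,|g(f)|\le\sum_{j=0}^k\binom kj\,\|(T-\lambda)^jf\|\,\|(T^*-\lambda')^{k-j}g\|\le C\,(\delta+\delta')^k.
\]
Letting $k\to\infty$ we get $g(f)=0$.
\end{proof}
Besides Birkhoff's theorem, we use four classical results.
\begin{itemize}
\item[(A)] {\em Maximal ergodic theorem\/} (see Petersen~\cite{pete}). If $f\in L^1$ is real, $\eta>0$ and $D=\{\sup_{n\ge1}S_nf/n>\eta\}$, then $\eta\,\mu(D)\le\int_Df\,d\mu$.
\item[(B)] {\em Cotlar's theorem\/} (\cite{cotl}; see also~\cite{pete}). For $f\in L^1$ the {\em ergodic Hilbert transform\/}
\[
Hf(x)=\lim_{N\to\infty}\sum_{0<|n|\le N}\frac{f(\tau^nx)}{n}
\]
exists almost everywhere, and $\mu\{|Hf|>t\}\le C_H\|f\|_1/t$ for $t>0$, with an absolute constant $C_H\ge1$. On $L^2$ the operator $H$ is bounded and $H^*=-H$. Note that $H1=0$.
\item[(C)] {\em H\"ormander's theorem\/} (Theorem~4.4.4 in~\cite{horm}). If $U$ is a continuous real subharmonic function on $\C$, there is an entire function $F_0$ with $F_0(0)=1$ such that $|F_0(z)|^2e^{-2U(z)}(1+|z|^2)^{-3}$ is integrable over $\C$.
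\item[(D)] {\em Jankov--von Neumann theorem\/} (Theorem~18.1 in Kechris~\cite{kech}). If $Z$ is a Polish space and a Borel subset of $X\times Z$ has a nonempty section over almost every $x$, then there is a Borel map $X\to Z$ whose value lies in that section for almost every $x$.
\end{itemize}

\section{Real cocycles with null Lyapunov exponent}\label{sec-cocycles}\noindent
All the functions in this section are real. Given $r\in L^1$ with zero mean and $\eta>0$, we define the {\em boundary map\/}
\begin{equation}\label{boundary}
b_\eta(x)=\inf_{n\in\Z}\,e^{S_nr(x)+\eta|n|}\in[0,1]\,.
\end{equation}
To see its meaning, take $r=\log|\varphi|-\log\rho$. Along the orbit of $x$, the solutions of the equation $Tf=\rho f$ are $f(\tau^nx)=f(x)/c(n,x)$. Hence $b_\eta(x)$ is the largest value of $|f(x)|$ for which the whole solution stays below the cut-off $e^{\eta|n|}$. For $\eta=0$ it may vanish almost everywhere (compare with Proposition~5.3 in~\cite{clos}). The next lemma says that it is positive for $\eta>0$, and that it equals $1$ outside a small set if $r$ is small.
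\begin{lema}\label{lema-boundary}
Let $r\in L^1$ have zero mean, let $\eta>0$ and put $v=-\log b_\eta$. Then:
\begin{itemize}
\item[(i)] $0\le v<\infty$ almost everywhere;
\item[(ii)] the function $u=r-v\circ\tau+v$ satisfies $\|u\|_\infty\le\eta$ and has zero mean;
\item[(iii)] if $r\in L^2$, then $\mu\{v>0\}\le2\,\|r\|_2^2/\eta^2$ and $\|u\|_2\le3\,\|r\|_2$.
\end{itemize}
\end{lema}
\begin{proof}
We have $v=\sup_{n\in\Z}(-S_nr-\eta|n|)$. The term $n=0$ shows that $v\ge0$. By Birkhoff's theorem $S_nr/|n|\to0$ almost everywhere as $|n|\to\infty$, so that $v$ is finite and (i) holds.
\par
From $(S_nr)\circ\tau=S_{n+1}r-r$ we obtain
\[
v\circ\tau-r=\sup_{m\in\Z}\,(-S_mr-\eta|m-1|)\,,
\]
and the right-hand side differs from $v$ by at most $\eta$. Thus $|u|\le\eta$. Moreover, $S_n(r-u)/n=(v\circ\tau^n-v)/n$ tends to $0$ in measure, whereas it tends to $\int(r-u)\,d\mu$ almost everywhere. This proves (ii).
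\par
The set $\{v>0\}$ is contained in $D_+\cup D_-$, where
\[
D_+=\Big\{\sup_{n\ge1}\frac1n\sum_{j=0}^{n-1}|r|\circ\tau^j>\eta\Big\}\,,\qquad
D_-=\Big\{\sup_{n\ge1}\frac1n\sum_{j=1}^{n}|r|\circ\tau^{-j}>\eta\Big\}\,.
\]
We apply (A) to $|r|$ and $\tau$, and to $|r|\circ\tau^{-1}$ and $\tau^{-1}$. By the Cauchy--Schwarz inequality, $\eta\,\mu(D_\pm)\le\|r\|_2\,\mu(D_\pm)^{1/2}$, which gives the first bound in (iii). Finally, $u=r$ outside $\{v>0\}\cup\{v\circ\tau>0\}$, a set of measure at most $4\|r\|_2^2/\eta^2$. Since $|u|\le\eta$, we conclude that $\|u\|_2^2\le5\|r\|_2^2$.
\end{proof}
The Hilbert transform of $u$ need not be bounded. We can make it so at the price of an error which is small in $L^2$.
\begin{lema}\label{lema-split}
There is an absolute constant $K$ with the following property. If $u$ has zero mean and $\|u\|_\infty\le\eta$, with $\eta>0$, then there is a function $w$ with zero mean such that
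\[
\|w\|_\infty\le K\eta\,,\qquad\|Hw\|_\infty\le K\eta\,,\qquad\|u-w\|_2\le\tfrac1{12}\|u\|_2\,.
\]
\end{lema}
\begin{proof}
In the real Hilbert space $L^2$ consider the convex symmetric sets
\begin{align*}
\mathcal B&=\{w\mid\|w\|_\infty\le1\,,\ \|Hw\|_\infty\le1\}\,,\\
\mathcal D&=\{h_1+Hh_2\mid h_1,h_2\in L^2,\ \|h_1\|_1+\|h_2\|_1\le1\}\,.
\end{align*}
Since $H^*=-H$, the polar set of $\mathcal D$ is $\mathcal B$. Hence $\mathcal B$ is closed and, by the bipolar theorem, the polar set of $\mathcal B$ is the closure of $\mathcal D$. Put $C_0=2C_H$. By (B), every $h\in\mathcal D$ satisfies
\begin{equation}\label{weak}
\mu\{|h|>t\}\le C_0/t\quad\text{for all } t>0\,.
\end{equation}
This inequality is preserved under convergence in measure, so it holds on the polar set of $\mathcal B$.
\par
Let $w_0$ be the point of $17C_0\eta\,\mathcal B$ nearest to $u$, and let $d=\|u-w_0\|_2$. We claim that $d\le\|u\|_2/12$. Assume that $d>0$, and put $h=(u-w_0)/d$ and $\sigma=\sup_{w\in\mathcal B}\langle w,h\rangle\ge0$. The nearest point $w_0$ maximizes $\langle\,\cdot\,,h\rangle$ over $17C_0\eta\,\mathcal B$, so that
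\begin{equation}\label{nearest}
\langle u,h\rangle=d+17C_0\,\eta\,\sigma\,.
\end{equation}
Take any $\sigma'>\sigma$. Then $h/\sigma'$ belongs to the polar set of $\mathcal B$, and~\eqref{weak} gives $\mu\{|h|>t\}\le C_0\sigma'/t$ for all $t>0$. Recalling that $\|h\|_2=1$, we get
\[
\int_{\{|h|\le t\}}h^2\,d\mu\le\int_0^t2s\,\mu\{|h|>s\}\,ds\le2C_0\sigma't\,,\qquad
\int_{\{|h|>t\}}|h|\,d\mu\le\Big(\frac{C_0\sigma'}{t}\Big)^{1/2}.
\]
With the choice $t=1/(288\,C_0\sigma')$ these bounds yield
\[
\langle u,h\rangle\le\|u\|_2\,(2C_0\sigma't)^{1/2}+\eta\,(C_0\sigma'/t)^{1/2}\le\tfrac1{12}\|u\|_2+17C_0\,\eta\,\sigma'.
\]
Letting $\sigma'\downarrow\sigma$ and comparing with~\eqref{nearest}, the claim follows.
\par
Now take $w=w_0-\int w_0\,d\mu$. Then $Hw=Hw_0$, and $\|u-w\|_2\le d$ because $u$ has zero mean. The statement holds with $K=34C_0$.
\end{proof}
By alternating the two lemmas we obtain the main result of the section. The sign of $v$ will be essential later.
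\begin{teor}\label{teor-cohom}
Let $r\in L^1$ have zero mean and let $\ep>0$. Then there exist a measurable function $v:X\to[0,\infty)$ and a function $w\in L^\infty$ such that
\[
r=w+v\circ\tau-v\quad\text{a.e.}\,,\qquad\|w\|_\infty\le\ep\,,\qquad\|Hw\|_\infty\le\ep\,.
\]
In particular, for almost every $x$,
\begin{equation}\label{minorant}
S_nw(x)\le S_nr(x)+v(x)\quad\text{for all } n\in\Z\,.
\end{equation}
\end{teor}
\begin{proof}
Put $\eta_j=2^{-j-1}\ep/K$ for $j\ge0$, and $r_0=r$. Given $r_j$ with zero mean, let $v_j$ and $u_j$ be the functions provided by Lemma~\ref{lema-boundary} for $r_j$ and $\eta_j$. Let $w_j$ be the function provided by Lemma~\ref{lema-split} for $u_j$ and $\eta_j$, and define $r_{j+1}=u_j-w_j$. This function is bounded and has zero mean, and
\begin{equation}\label{step}
r_j=w_j+v_j\circ\tau-v_j+r_{j+1}\,.
\end{equation}
For $j\ge1$ we have $r_j\in L^2$, so that $\|r_{j+1}\|_2\le\|u_j\|_2/12\le\|r_j\|_2/4$. Consequently $\|r_j\|_2\le4^{1-j}\|r_1\|_2$, and
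\[
\mu\{v_j>0\}\le2\,\|r_j\|_2^2/\eta_j^2=O(4^{-j})\,.
\]
By the Borel--Cantelli lemma, the series $v=\sum_jv_j$ has only finitely many nonzero terms at almost every point. Thus $0\le v<\infty$ almost everywhere, and we redefine $v$ as $0$ on the exceptional set.
\par
Since $\sum_jK\eta_j=\ep$, the series $w=\sum_jw_j$ and $\sum_jHw_j$ converge in $L^\infty$ to functions bounded by $\ep$. The second sum is $Hw$, because $H$ is continuous on $L^2$. Adding~\eqref{step} for $0\le j<J$ and letting $J\to\infty$, in measure, we arrive at $r=w+v\circ\tau-v$. Then $S_nr=S_nw+v\circ\tau^n-v$, and~\eqref{minorant} follows from $v\ge0$.
\end{proof}

\section{Entire functions dominated by the cocycle}\label{sec-entire}\noindent
We begin with a deterministic result. We write $z=s+iy$ for a complex variable, and $\Delta F(n)=F(n+1)-F(n)$.
\begin{prop}\label{prop-entire}
Let $0<\ep\le1/13$ and let $(w_n)_{n\in\Z}$ be a real sequence such that, for every $m\in\Z$, the limit below exists and
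\begin{equation}\label{hyp}
|w_m|\le\ep\,,\qquad\Big|\lim_{N\to\infty}\sum_{0<|k|\le N}\frac{w_{m+k}}{k}\Big|\le\ep\,.
\end{equation}
Put $w(t)=w_n$ for $t\in[n,n+1)$ and $G(s)=\int_0^sw(t)\,dt$. Then there exist an entire function $F$ with $F(0)=1$ and constants $M,M'>0$ such that:
\begin{itemize}
\item[(i)] $|F(z)|\le M\,e^{G(s)+13\ep|y|}\,(1+|z|)^{-2}$ for every $z\in\C$;
\item[(ii)] $|\Delta^kF(n)|\le M'(273\,\ep)^k\,e^{G(n)}\,(1+|n|)^{-2}$ for every $k\ge0$ and $n\in\Z$.
\end{itemize}
\end{prop}
\begin{proof}
{\it Step 1: a bounded Cauchy integral\/}. For $y>0$ we define
\[
\Phi(z)=\lim_{N\to\infty}\frac1\pi\int_{-N}^N\frac{w(t)}{t-z}\,dt\,.
\]
Let us first take $z=s+i$, with $s\in[m,m+1)$ and $m\in\Z$. The integrals $I_k=\int_{m+k}^{m+k+1}(t-z)^{-1}dt$ satisfy $|I_0|\le1$ and, for $k\ne0$,
\[
\Big|I_k-\frac1k\Big|\le\frac{\sqrt2}{|k|\max(1,|k|-1)}\le\frac3{k^2}\,.
\]
Shifting the interval $[-N,N]$ by a fixed amount does not affect the limit. Hence, by~\eqref{hyp}, the limit exists and $|\Phi(s+i)|\le(2+\pi^2)\,\ep/\pi\le4\ep$.
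\par
The difference $(t-z)^{-1}-(t-i)^{-1}$ is integrable in $t$, locally uniformly in $z$. Therefore $\Phi$ is well defined and holomorphic for $y>0$, and
\[
|\Phi'(z)|\le\frac\ep\pi\int_\R\frac{dt}{|t-z|^2}=\frac\ep y\,.
\]
Integrating vertically from the line $y=1$ we get
\begin{equation}\label{logbound}
|\Phi(s+iy)|\le4\ep+\ep\,|\log y|\quad\text{for } y>0\,.
\end{equation}
The Phragm\'en--Lindel\"of principle in the half-plane $y\ge1$ then shows that
\begin{equation}\label{bounded}
|\Phi(s+iy)|\le4\ep\quad\text{for } y\ge1\,.
\end{equation}
Note also that $\im\Phi$ is the Poisson integral of $w$.
\par
{\it Step 2: a subharmonic function\/}. Let $E$ be the imaginary part of the primitive of $\Phi$ which vanishes at $i$. It is harmonic for $y>0$, with $\partial_sE=\im\Phi$ and $\partial_yE=\re\Phi$. By~\eqref{logbound}, $|E(s+i)-E(s+iy)|\le5\ep$ for $0<y<1$. On the other hand,
\[
E(s+iy)-E(iy)=\int_0^s\im\Phi(t+iy)\,dt\longrightarrow G(s)\quad\text{as } y\downarrow0\,.
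\]
It follows that $|E(s+i)-G(s)|\le10\ep$ for all $s\in\R$. Now define on the whole plane
\[
U(s+iy)=E\big(s+i(1+|y|)\big)+4\ep|y|\,.
\]
This function is continuous, and harmonic off the real axis. Its distributional Laplacian is the measure $2(\re\Phi(s+i)+4\ep)\,ds$ on the real axis, which is nonnegative by~\eqref{bounded}. So $U$ is subharmonic and, again by~\eqref{bounded},
\begin{equation}\label{Ubound}
U(s+iy)\le G(s)+10\ep+8\ep|y|\,.
\end{equation}
\par
{\it Step 3: proof of\/} (i). Let $F_0$ be given by (C) for this $U$. We bound $|F_0(z)|^2$ by its mean over the unit disc centered at $z$. Using~\eqref{Ubound} and the fact that $G$ is $\ep$-Lipschitz, we obtain a constant $M_0$ such that
\[
|F_0(z)|\le M_0\,(1+|z|)^3\,e^{G(s)+8\ep|y|}\quad\text{for all } z\in\C\,.
\]
Since $|\sin(\ep z)/(\ep z)|\le C_\ep\,e^{\ep|y|}/(1+|z|)$, the function
\[
F(z)=F_0(z)\Big(\frac{\sin\ep z}{\ep z}\Big)^5
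\]
satisfies $F(0)=1$ and (i).
\par
{\it Step 4: proof of\/} (ii). The case $k=0$ is contained in (i). For $k\ge1$,
\[
\Delta^kF(n)=\int_{[0,1]^k}F^{(k)}(n+t_1+\dots+t_k)\,dt_1\cdots dt_k\,.
\]
Put $\sigma=13\ep\le1$ and $R=k/\sigma$. If $z$ lies at distance $R$ from some point of $[n,n+k]$, then $|z-n|\le k+R$ and $|y|\le R$, so that
\[
G(s)+\sigma|y|\le G(n)+\sigma(k+R)+\sigma R\le G(n)+3k\,,\qquad\frac1{1+|z|}\le\frac{1+k+R}{1+|n|}\,.
\]
By (i), Cauchy's estimate and $k!\,R^{-k}\le\sigma^k$,
\[
|\Delta^kF(n)|\le M\,(\sigma e^3)^k\,(1+k+k/\sigma)^2\,e^{G(n)}\,(1+|n|)^{-2}.
\]
As $e^3<21$ and $21\sigma=273\,\ep$, this proves (ii).
\end{proof}
We return to a weight $\varphi$. Along the orbit of $x\in X$, the operator $T$ acts on sequences $A\in\C^\Z$ as the weighted shift
\[
(T_xA)(n)=\varphi(\tau^nx)\,A(n+1)\,,\quad n\in\Z\,.
\]
\begin{teor}\label{teor-orbit}
For every $\delta>0$ there is a Borel map $X\to\C^\Z$, $x\mapsto A_x$ such that, for almost every $x$, $A_x(0)\ne0$ and
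\begin{equation}\label{orbit}
\big|\big((T_x-\rho)^kA_x\big)(n)\big|\le\frac{\delta^k}{(1+|n|)^2}\quad\text{for all } k\ge0\,,\ n\in\Z\,.
\end{equation}
\end{teor}
\begin{proof}
Choose $0<\ep\le1/13$ with $273\,\ep\rho\le\delta$, and let $v$ and $w$ be given by Theorem~\ref{teor-cohom} for $r=\log|\varphi|-\log\rho$. For almost every $x$, the sequence $w_n=w(\tau^nx)$ satisfies~\eqref{hyp}, since the limit there is $Hw(\tau^mx)$. For this sequence $G(n)=S_nw(x)$, and~\eqref{minorant} reads
\[
e^{G(n)}\le e^{v(x)}\,|c(n,x)|\quad\text{for all } n\in\Z\,.
\]
Fix such an $x$, take $F$ and $M'$ from Proposition~\ref{prop-entire}, and put
\[
A(n)=a\,\frac{F(n)}{c(n,x)}\,,\qquad a=\frac{e^{-v(x)}}{M'}\,.
\]
Then $A(0)=a\ne0$. By~\eqref{cocycle}, $(T_xA)(n)=a\rho\,F(n+1)/c(n,x)$, and by induction
\[
\big((T_x-\rho)^kA\big)(n)=a\,\rho^k\,\frac{\Delta^kF(n)}{c(n,x)}\,.
\]
Thus Proposition~\ref{prop-entire}~(ii) shows that $A$ satisfies~\eqref{orbit}.
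\par
The pairs $(x,A)$ for which $A(0)\ne0$ and~\eqref{orbit} holds form a Borel subset of $X\times\C^\Z$. We have just seen that almost all its sections are nonempty, and (D) provides the required map.
\end{proof}

\section{Hyperinvariant subspaces for weighted translation operators}\label{sec-main}\noindent
We now pass from sequences on the orbits to functions on $X$. The summable decay in~\eqref{orbit} makes it possible to superpose the sequences coming from all the points of an orbit, and the result is a bounded function.
\begin{teor}\label{teor-vectors}
Let $\varphi$ be a weight and $\delta>0$. For $|\lambda|=\rho$, let $V(\lambda,\delta)$ be the set of functions $f\in L^\infty$ which satisfy~\eqref{goal}. Then:
\begin{itemize}
\item[(i)] $V(\lambda,\delta)\ne\{0\}$ for every $\lambda$ with $|\lambda|=\rho$;
\item[(ii)] for every nonzero $g\in L^1$ there exist $\lambda$ with $|\lambda|=\rho$ and $f\in V(\lambda,\delta)$ such that $\langle f,g\rangle\ne0$.
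\end{itemize}
\end{teor}
\begin{proof}
Let $\zeta\in\C$ with $|\zeta|=1$. Given a measurable family of sequences $B=(B_x)_{x\in X}$ with $|B_x(n)|\le C(1+|n|)^{-2}$ for almost every $x$, we define
\[
(\Sigma_\zeta B)(\xi)=\sum_{n\in\Z}\zeta^n\,B_{\tau^{-n}\xi}(n)\,,\quad\xi\in X\,.
\]
Then $\|\Sigma_\zeta B\|_\infty\le3C$. The change of index $n=m+1$ gives
\[
(T\Sigma_\zeta B)(\xi)=\sum_{m\in\Z}\zeta^{m+1}\,\varphi(\xi)\,B_{\tau^{-m}\xi}(m+1)=\zeta\sum_{m\in\Z}\zeta^m\,\big(T_{\tau^{-m}\xi}\,B_{\tau^{-m}\xi}\big)(m)\,,
\]
that is,
\begin{equation}\label{intertwine}
(T-\rho\zeta)\,\Sigma_\zeta B=\zeta\,\Sigma_\zeta\widetilde B\,,\quad\text{where }\widetilde B_x=(T_x-\rho)B_x\,.
\end{equation}
Let $A_x$ be given by Theorem~\ref{teor-orbit}. For a measurable function $\theta$ on $X$ with $|\theta|\le1$, let $f_{\zeta,\theta}=\Sigma_\zeta B$ for the family $B_x=\theta(x)A_x$. Iterating~\eqref{intertwine} and using~\eqref{orbit}, we find that $f_{\zeta,\theta}\in V(\rho\zeta,\delta)$.
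\par
To prove (i), take $a>0$ such that the set $\{x\mid|A_x(0)|\ge a\}$ has positive measure, and $N$ such that $\sum_{|n|>N}(1+|n|)^{-2}\le a/2$. Inside that set choose $D$ of positive measure with $D\cap\tau^nD=\emptyset$ for $0<|n|\le N$, and let $\theta$ be the indicator function of $D$. For $\xi\in D$, the terms with $0<|n|\le N$ in the series defining $f_{\zeta,\theta}(\xi)$ vanish. Hence $|f_{\zeta,\theta}|\ge a/2$ almost everywhere on $D$, whatever the value of $\zeta$.
\par
To prove (ii), suppose that $\langle f_{\zeta,\theta},g\rangle=0$ for all $\zeta$ and $\theta$. This pairing is an absolutely convergent Fourier series in $\zeta$. Its constant term must vanish, so that
\[
\int_X\theta(x)\,A_x(0)\,g(x)\,d\mu(x)=0\quad\text{for every }\theta\,.
\]
As $A_x(0)\ne0$ almost everywhere, it follows that $g=0$.
\end{proof}
The main result holds in any function space between $L^\infty$ and $L^1$, and in particular in $L^p$ for $1\le p\le\infty$.
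\begin{teor}\label{teor-main}
Let $\tau$ be an ergodic automorphism of a nonatomic standard probability space, let $\varphi\in L^\infty$ with $\log|\varphi|\in L^1$, and put $\rho=\exp\int\log|\varphi|\,d\mu$. Let $Y$ be a Banach space with continuous inclusions $L^\infty\subseteq Y\subseteq L^1$ on which $Tf=\varphi\,(f\circ\tau)$ is bounded. Then, for every $\lambda$ with $|\lambda|=\rho$:
\begin{itemize}
\item[(i)] $\cN_T(\lambda,\delta)$ is a nontrivial hyperinvariant subspace of $Y$ for $0<\delta<2\rho$;
\item[(ii)] $\cN_T(\lambda,\delta_1)\subsetneq\cN_T(\lambda,\delta_2)$ for $0<\delta_1<\delta_2<2\rho$.
\end{itemize}
Moreover, if $Y=L^p$ with $1\le p<\infty$ and $\delta>0$, then the subspaces $\cN_T(\lambda,\delta)$ with $|\lambda|=\rho$ span a dense subspace of $Y$.
\end{teor}
\begin{proof}
Since $L^\infty$ is continuously included in $Y$, we have $V(\lambda,\delta)\subseteq\cE_T(\lambda,\delta)$. By Theorem~\ref{teor-vectors}~(i) and Lemma~\ref{lema-local}~(i), $\cN_T(\lambda,\delta)$ is nonzero and hyperinvariant. It is proper for $\delta<2\rho$ as soon as (ii) is proved.
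\par
Let $0<\delta_1<\delta_2<2\rho$. Choose $\lambda'$ with $|\lambda'|=\rho$ and $\gamma>0$ such that
\[
\delta_1+\gamma<|\lambda-\lambda'|<\delta_2-3\gamma\,.
\]
We apply Theorem~\ref{teor-vectors}~(i) to the operator $T'$ in~\eqref{transpose}, and obtain a nonzero $g\in L^\infty$ with $\|(T'-\lambda')^kg\|_\infty\le3\gamma^k$ for all $k\ge0$. Since $Y$ is continuously included in $L^1$, the functional $\langle\,\cdot\,,g\rangle$ belongs to $\cE_{T^*}(\lambda',\gamma)$. By Lemma~\ref{lema-local}~(iii), it vanishes on $\cN_T(\lambda,\delta_1)$.
\par
On the other hand, Theorem~\ref{teor-vectors}~(ii) gives $\lambda''$ and $f\in\cE_T(\lambda'',\gamma)$ with $\langle f,g\rangle\ne0$. Lemma~\ref{lema-local}~(iii) forces $|\lambda''-\lambda'|\le2\gamma$. Then $\gamma+|\lambda-\lambda''|<\delta_2$, and $f\in\cE_T(\lambda,\delta_2)$ by Lemma~\ref{lema-local}~(ii). Thus $f$ lies in $\cN_T(\lambda,\delta_2)$ but not in $\cN_T(\lambda,\delta_1)$, and (ii) holds.
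\par
The last assertion follows from Theorem~\ref{teor-vectors}~(ii) and the Hahn--Banach theorem, because the dual of $L^p$ is contained in $L^1$ for $p<\infty$.
\end{proof}

\subsection{The case of Bishop operators}
An irrational rotation is ergodic for the Lebesgue measure, and $\int_0^1\log x\,dx=-1$. This is all that we need in order to answer Bishop's question.
\begin{coro}\label{coro-bishop}
For every real $\alpha$ and every $1\le p\le\infty$, the Bishop operator $T_\alpha$ has a nontrivial hyperinvariant subspace in $L^p[0,1)$. If $\alpha$ is irrational, the subspaces $\cN_{T_\alpha}(1/e,\delta)$, $0<\delta<2/e$, form a strictly increasing chain of nontrivial hyperinvariant subspaces.
\end{coro}
\begin{proof}
For irrational $\alpha$, apply Theorem~\ref{teor-main} with $\rho=1/e$. The rational case is well known. If $\alpha$ has denominator $q$ in lowest terms, then $T_\alpha^q$ is the operator of multiplication by the nonconstant function $m(x)=\prod_{j=0}^{q-1}\{x+j/q\}$. For $t$ strictly between the essential bounds of $m$, the subspace $\cN_{T_\alpha^q}(0,t)$ consists of the functions which vanish on $\{m>t\}$. It is nontrivial, and it is invariant under every operator commuting with $T_\alpha$.
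\end{proof}
In the same way, Theorem~\ref{teor-main} covers the operators $f\mapsto\varphi(x)f(\{x+\alpha\})$ of~\cite{macd} for every irrational $\alpha$ and every $\varphi\not\equiv0$ analytic near $[0,1]$, since such a weight has finitely many zeros, all of finite order. It also covers every ergodic translation of a torus $[0,1)^d$ with a nonzero polynomial weight.
\begin{nota}\label{nota-hs}
For $p=2$ there is another route to an invariant subspace, which we have not seen recorded and which is not used above. The direct integral $\widetilde T$ of the operators $\zeta T$ over $|\zeta|=1$ belongs to the $\mathrm{II}_1$ factor $L^\infty\rtimes_\tau\Z$. Its Brown measure is rotation invariant and its Fuglede--Kadison determinant is $\rho>0$, so this measure is not a point mass (see Dykema and Schultz~\cite{dysc} for Brown measures of such operators). By the theorem of Haagerup and Schultz~\cite{hasc}, $\widetilde T$ has a nontrivial invariant projection in the factor. The fibers of this projection are invariant for $T$, and they cannot be almost all scalar, because the center of the factor is trivial. This argument is confined to Hilbert space. It does not provide the bounded vectors~\eqref{goal}, on which our treatment of all the spaces $L^p$ depends.
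\end{nota}
\begin{nota}
If a nonzero bounded function $\varphi$ vanishes on a set of positive measure, the closure of the range of $T$ is a nontrivial hyperinvariant subspace. So the only weighted translation operators over $\tau$ left outside Theorem~\ref{teor-main} and this observation are those with $\varphi\ne0$ almost everywhere and $\int\log|\varphi|\,d\mu=-\infty$. Their cocycle cannot be normalized to have null exponent, and we make no claim about them.
\end{nota}

\subsection{Bilateral shifts with ergodic weights}
The sequences of Theorem~\ref{teor-orbit} can also be used without leaving the orbit. Invariant subspaces of the shifts $T_x$ are obvious, since the sequences supported on a left half-line form one, but hyperinvariant subspaces are not.
\begin{coro}
Let $\varphi$ be a weight. For almost every $x$, the bilateral weighted shift $T_x$ has a nontrivial hyperinvariant subspace in $\ell^p(\Z)$ for every $1\le p\le\infty$.
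\end{coro}
\begin{proof}
Fix $0<\delta<\rho$. By Theorem~\ref{teor-orbit}, for almost every $x$ there is a sequence $A\ne0$ with $\|(T_x-\rho)^kA\|_{\ell^1}\le3\delta^k$ for all $k\ge0$. Hence $\cN_{T_x}(\rho,\delta)\ne\{0\}$ in every $\ell^p(\Z)$.
\par
The transpose of $T_x$ is $(T_x^{\,t}B)(n)=\varphi(\tau^{n-1}x)B(n-1)$. The reflection $n\mapsto-n$ turns it into the shift associated with $T'$ along the $\tau^{-1}$-orbit of $x$, and multiplication by $(-1)^n$ conjugates it to its opposite. So Theorem~\ref{teor-orbit}, applied to $T'$, gives for almost every $x$ a sequence $B\ne0$ with $\|(T_x^{\,t}+\rho)^kB\|_{\ell^1}\le3\delta^k$ for all $k\ge0$. As $2\rho>2\delta$, Lemma~\ref{lema-local}~(iii) shows that the nonzero functional defined by $B$ vanishes on $\cN_{T_x}(\rho,\delta)$. This hyperinvariant subspace is therefore nontrivial.
\end{proof}

\end{document}
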